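\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{lemmaA}{Lemma}[section]
\newtheorem{theoremA}[lemmaA]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathfrak h}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\Hk}{H_{\rm kin}}
\newcommand{\Hfr}{H^{\rm fr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{{\rm Re}\,}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\ran}{Ran}
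\DeclareMathOperator{\dom}{Dom}

\begin{document}

\title[Singular continuous spectrum in non-relativistic QED]{On the Absence of Singular Continuous Spectrum in Non-Relativistic QED}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study atoms and ions with any number of electrons in the Pauli-Fierz model, with spin and without infrared cutoff. For a small fixed fine structure constant we prove a Mourre estimate at \emph{every} energy outside a closed countable set, which consists of the eigenvalues and the ionization thresholds of the interacting system. In particular, the singular continuous spectrum is empty. No golden rule condition is assumed.
\end{abstract}
\maketitle

\section{Introduction and Main Result}

Bach, Fr\"ohlich and Sigal \cite{BFS} and Bach, Fr\"ohlich, Sigal and Soffer \cite{BFSS} showed that an atom weakly coupled to the quantized radiation field has absolutely continuous spectrum outside small neighborhoods of the ground state energy and of the ionization thresholds. Near the excited levels this requires a golden rule condition. Under such a condition the lifetimes were determined by Hasler, Herbst and Huber \cite{HHH} and in \cite{AFFS}. The neighborhood of the ground state energy was treated by Fr\"ohlich, Griesemer and Sigal \cite{FGS}, who note that the problem near the threshold had also remained open. There are further results for infrared regularized interactions, away from thresholds \cite{Sk} or for confined particles \cite{GGM}.

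We show that there is no singular continuous spectrum at \emph{any} energy. This is the analogue for non-relativistic QED of the theorems of Balslev and Combes \cite{BC} and of Perry, Sigal and Simon \cite{PSS}. To our knowledge it has not appeared even for hydrogen. The neighborhoods left out in \cite{BFS,BFSS} have positive length for each fixed coupling. They contain infinitely many atomic levels, as well as states in which several arbitrarily slow electrons leave the ion with their infrared clouds. We therefore do not perturb around the atomic levels.

We first describe the model, in the units of \cite{HHH}. Let $\alpha$ be the fine structure constant and $g:=\alpha^{3/2}$. Let $\cF$ be the symmetric Fock space over $\h:=L^2(\R^3;\C^3)$, with vacuum $\Omega$, field energy $H_f:=\dG(|k|)$ and field operators $\Phi(f):=a(f)+a^*(f)$. The ultraviolet cutoff is a smooth real function $\kappa$ on $(0,\infty)$ such that every $(r\partial_r)^l\kappa$ is bounded and decays faster than any power. By Cauchy's estimates this includes the cutoffs of \cite{HHH}. We set
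$$
G_a(k):=\frac{\kappa(|k|)}{\sqrt{4\pi^2|k|}}\Big(e_a-\frac{k_ak}{|k|^2}\Big),\qquad G:=(G_1,G_2,G_3),\qquad \tilde G:=-i\alpha k\times G,
$$
and $f_x:=e^{-i\alpha k\cdot x}f$ for $f\in\h$. For $N$ electrons and a nucleus of charge $\mathcal Z\ge0$, the Hamiltonian on $\cH_N:=\bigwedge^NL^2(\R^3;\C^2)\otimes\cF$ is
\begin{gather*}
H_N:=\sum_{j=1}^N\big\{\pi_j^2+g\,\sigma_j\cdot\Phi(\tilde G_{x_j})\big\}+V+H_f,\\
\pi_j:=p_j+g\Phi(G_{x_j}),\qquad V:=-\sum_j\frac{\mathcal Z}{|x_j|}+\sum_{i<j}\frac1{|x_i-x_j|}.
\end{gather*}
Here $p_j=-i\nabla_{x_j}$, and $\sigma_j$ are the Pauli matrices of electron $j$. In particular $H_0=H_f$. For small $\alpha$ the operator $H_N$ is self-adjoint on the domain of $\Hk:=-\Delta+H_f$.

We write $\Hfr_M$ for the same operator with $M$ electrons, with $\mathcal Z=0$, and without antisymmetrization. The self-energy of an electron is $E_*:=\inf\sigma(\Hfr_1)$. Denoting the set of eigenvalues by $\sigma_{pp}$, we define the \emph{thresholds} and the exceptional set by
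$$
\cT_N:=\bigcup_{0\le N'<N}\big(\sigma_{pp}(H_{N'})+(N-N')E_*\big),\qquad \cE_N:=\cT_N\cup\sigma_{pp}(H_N).
$$
Finally, let $y:=i\nabla_k$ and $\sym(AB):=\frac12(AB+BA)$. The generator of dilations is
$$
D:=\sum_j\sym(x_j\cdot p_j)+\dG(d),\qquad d:=\sym(y\cdot k).
$$

\begin{theorem}\label{Thm:Main}
For all $N$, $\mathcal Z$ and $\kappa$ there is $\alpha_0>0$ such that the following holds for $0<\alpha\le\alpha_0$.
\begin{itemize}
\item[a)] The sets $\cT_N$ and $\cE_N$ are closed and countable. The eigenvalues of $H_N$, counted with multiplicity, can accumulate only at $\cT_N$.
\item[b)] For every $\lambda\in\R\setminus\cE_N$ there are $c>0$ and an open interval $I\ni\lambda$ such that
$$\one_I(H_N)\,i[H_N,D]\,\one_I(H_N)\ge c\,\one_I(H_N).$$
\item[c)] For $a>1/2$ the limits $\la D\ra^{-a}(H_N-\lambda\mp i0)^{-1}\la D\ra^{-a}$ exist in norm, locally uniformly in $\lambda\in\R\setminus\cE_N$. The singular continuous spectrum of $H_N$ is empty.
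\end{itemize}
\end{theorem}

The proof is given in Section \ref{sec:2}. With the Riemann-Lebesgue lemma and Lemma \ref{Lm:Mourre} c), it shows that only superpositions of eigenvectors can survive for all times.

\begin{cor}
Let $0<\alpha\le\alpha_0$. For all $\phi,\psi\in\cH_N$,
$$\la\phi,e^{-itH_N}\psi\ra=\sum_{\lambda\in\sigma_{pp}(H_N)}e^{-it\lambda}\la\phi,\one_{\{\lambda\}}(H_N)\psi\ra+o(1)\qquad(|t|\to\infty).$$
If $\phi,\psi\in\bigcap_l\dom(D^l)$ and $f\in C_0^\infty(\R\setminus\cE_N)$, then $\la\phi,e^{-itH_N}f(H_N)\psi\ra$ decays faster than any power of $t$.
\end{cor}

\begin{rem}
For hydrogen, $\cT_1=\{E_*\}$. For general $N$ we assume nothing about binding, degeneracies or transition rates. We do not prove that all excited eigenvalues disappear, and we do not estimate $\alpha_0$.
\end{rem}

\begin{rem}
Up to a normal ordering constant, $H_N$ is the sum of the operator $H_g$ of \cite{HHH} and the energy of free longitudinal photons. These are included only to avoid discontinuous polarization vectors. They change neither the eigenvalues nor $E_*$, and their vacuum sector reduces $H_N$ and $D$. So the theorem holds for $H_g$.
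\end{rem}

\begin{rem}
The proof has two main parts. One is a Mourre estimate for $M$ free electrons down to the bottom of their spectrum (Theorem \ref{Thm:Free}). The other shows that the Mourre estimate can fail outside $\cT_N$ only at an eigenvalue. For Schr\"odinger operators this follows from local compactness. Here infinitely many soft photons have to be excluded, at energies where the electrons are not known to be localized at any rate. We first bound the photon cloud without such a rate, use this bound to obtain a rate, and then use the rate to improve the bound.
\end{rem}

\begin{rem}
Several tools are borrowed. The induction over subsystems follows \cite{PSS,ABG}. Partitions of unity in Fock space come from \cite{DG}; for massless photons, and for the gain from a gauge transformation, see \cite{GLL,LL}. The removal of the hard photon part of $D$ by a virial identity is an idea of \cite{FGS}. The radial photon variable is that of \cite{JP}. Estimates based on electrons being slower than light appear in \cite{FGSch}, and a localization in the distance between particles is used in \cite{FLST} to exclude binding of polarons. The results on one free electron in Appendix \ref{sec:one} are essentially known \cite{Pi,Ch,FP}. We prove them in the form and scaling that we need.
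\end{rem}

\section{Proof of the Main Result}\label{sec:2}

This section contains the induction on $N$. It rests on three statements about approximate eigenvectors, Lemmas \ref{Lm:Escape}, \ref{Lm:Virial} and \ref{Lm:Cloud}, whose proofs are postponed to Section \ref{sec:3}.

We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on $N,\mathcal Z,\kappa$ unless stated otherwise. We put $\la A\ra_\psi:=\la\psi,A\psi\ra$ and $\|\psi\|_1:=\|(\Hk+1)^{1/2}\psi\|$. We fix a smooth non-increasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and define
$$\chi_L:=\chi(|x|/L),\qquad \varphi_s:=1-\chi(|k|/s),\qquad q_s:=\varphi_{s/2}-\varphi_s,$$
where $x=(x_1,\dots,x_N)$. The frequency $s$ is always a power of $2$.

Let $H$ be $H_N$ or $\Hfr_M$. The usual bounds on $a(f)$ and $a^*(f)$ in terms of $\|(1+|k|^{-1/2})f\|$ give $\|(H-\Hk-V)\psi\|\lesssim g\|(\Hk+1)\psi\|$. The group $e^{i\theta D}$ preserves $\dom(\Hk)$, and $e^{-i\theta D}He^{i\theta D}(\Hk+1)^{-1}$ is smooth in $\theta$. Since $i[\Phi(f),\dG(b)]=\Phi(-ibf)$, we have, with $f':=-idf$,
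\begin{equation}\label{Eq:Comm}
H':=i[H,D]=\sum_j\big\{2\Re\pi_j\cdot(p_j+g\Phi(G'_{x_j}))+g\sigma_j\cdot\Phi(\tilde G'_{x_j})\big\}+V+H_f .
\end{equation}
In particular
\begin{equation}\label{Eq:Crude}
H'\ge H-Cg(\Hk+1).
\end{equation}
We also use the IMS formula, for real functions $f(x)$, and the pull-through formula:
\begin{gather}
\la H-\lambda\ra_{f\psi}=\Re\la f^2\psi,(H-\lambda)\psi\ra+\||\nabla f|\psi\|^2,\label{Eq:IMS}\\
(H-\lambda+|k|)a(k)\psi=a(k)(H-\lambda)\psi-S(k)\psi,\label{Eq:Pull}\\
S(k):=g\sum_je^{-i\alpha k\cdot x_j}\big(2G(k)\cdot\pi_j+\tilde G(k)\cdot\sigma_j\big).\notag
\end{gather}

A \emph{Weyl sequence} at $\lambda$ is a sequence of unit vectors $\psi_n$ with $(H-\lambda)\psi_n\to0$. After a spectral cutoff, which changes $\psi_n$ by $o(1)$ in the graph norm, we may assume $\|(H-\lambda)\psi_n\|_1\to0$. We call the sequence
\begin{itemize}
\item \emph{tight} if $\beta(L):=\limsup_n\|\one_{|x|\ge L}\psi_n\|\to0$ as $L\to\infty$,
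\item \emph{escaping} if $\chi_L\psi_n\to0$ for every $L$,
\item \emph{critical} if it is tight and $\la H'\ra_{\psi_n}\to0$.
\end{itemize}
Let $\rho_H(\lambda)$ be the infimum of $\liminf\la H'\ra_{\psi_n}$ over all Weyl sequences at $\lambda$, and $\rho_H^\infty(\lambda)$ the infimum over the escaping ones, with $\inf\emptyset=\infty$. The estimate in Theorem \ref{Thm:Main} b) is equivalent to $\rho_H(\lambda)>0$.

Finally, a bounded sequence $u_n$ in the tensor product of $\h$ with another Hilbert space is \emph{$\h$-tight} if for each $\epsilon>0$ there is a finite rank projection $Q$ in $\h$ with $\limsup\|(1-Q)u_n\|<\epsilon$.

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Part c) follows from a), b) and Lemma \ref{Lm:Mourre} c). We prove a), b) and $\rho_{H_N}\ge0$ by induction. For $N=0$ they are clear, since $H_0'=H_0$. Assume them for fewer than $N$ electrons and put $H:=H_N$. Then $\cT_N=\cE_{N-1}+E_*$ is closed and countable. By \eqref{Eq:Crude}, $\rho_H(\lambda)>0$ for $\lambda\ge1$.

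\emph{Reduction to critical sequences:} Lemma \ref{Lm:Escape} and the induction hypothesis give $\rho^\infty_H\ge0$. The infimum in that lemma is attained when it is finite, by lower semicontinuity. Hence $\rho^\infty_H>0$ outside $\cT_N$.

Given a Weyl sequence, we pass to a subsequence and let $L_n\to\infty$ so slowly that $\chi_{L_n}\psi_n$ is tight and $\one_{L_n/2\le|x|\le4L_n}\psi_n\to0$. Then $H-\lambda$ annihilates $\chi_{L_n}\psi_n$ and $(1-\chi_{L_n})\psi_n$ in the limit. By \eqref{Eq:IMS}, $\la H'\ra_{\psi_n}$ is the sum of the expectations in these two vectors, up to $o(1)$. The first expectation is asymptotically non-negative by Lemma \ref{Lm:Virial}, and the second vector is escaping. Hence $\rho_H\ge0$. Moreover, if $\lambda\notin\cT_N$, every Weyl sequence with $\la H'\ra_{\psi_n}\to0$ has a critical subsequence.

Fix $\lambda_0\in\sigma(H)\setminus\cT_N$ with $\lambda_0\le1$. It remains to prove two claims.
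\begin{itemize}
\item[(i)] If there is a critical sequence at $\lambda_0$, then $\lambda_0$ is an eigenvalue.
\item[(ii)] There is no infinite orthonormal sequence of eigenvectors whose eigenvalues converge to $\lambda_0$.
\end{itemize}
In the rest of this section $\lambda$ is close to $\lambda_0$. Constants may depend on $\alpha$ and $\lambda_0$, but not on $\lambda$ or on the sequence.

\emph{A propagation estimate:} Choose $c_0$ with $H+c_0\ge1$, and put
$$R:=(H+c_0)^{-1},\qquad \eta(v):=\|(R-(\lambda+c_0)^{-1})v\|.$$
There are $c,L_0>0$ such that for all $v$
\begin{equation}\label{Eq:AtInf}
c\|v\|^2\le\la RH'R\ra_v+L_0\big(\|\chi_{L_0}v\|^2+\eta(v)^2\big).
\end{equation}
Indeed, suppose that $\lambda=\lambda_0$ and that unit vectors $v_n$ violate this with $L_0=n$. Since $RH'R$ is bounded, $Rv_n/\|Rv_n\|$ is an escaping Weyl sequence. Thus $\rho^\infty_H(\lambda_0)\le c(\lambda_0+c_0)^2$, which is false for small $c$. After a change of constants, \eqref{Eq:AtInf} extends to $\lambda$ near $\lambda_0$.

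Let $h\in C_0^\infty(\R)$ be real, $F'=h^2$, $T\ge1$ and $\|u\|\le1$. We apply \eqref{Eq:AtInf} to $v=h(D/T)u$. Since $RH'R=-i[R,D]$, Lemma \ref{Lm:Mourre} d) gives
$$\la RH'R\ra_v=-T\la i[R,F(D/T)]\ra_u+O(T^{-1})\lesssim T\eta(u)+T^{-1}.$$
The commutators of $h(D/T)$ with $R$ and with $\chi_L$ are $O(T^{-1})$, uniformly in $L$. Hence, with a constant depending on $h$,
\begin{equation}\label{Eq:Prop}
\|h(D/T)u\|^2\lesssim\|h(D/T)\chi_{L_0}u\|^2+T\eta(u)+T^{-1}.
\end{equation}
This also holds in $\cH_N\otimes\cF$, with all operators acting on the first factor.

\emph{Removal of the softest photons:} Let $I_s:\cH_N\to\cH_N\otimes\cF$ be the second quantization of the isometry $f\mapsto(\varphi_sf,(1-\varphi_s^2)^{1/2}f)$. It intertwines the field energies and changes the coupling functions only for $|k|\le2s$. So $(H\otimes1+1\otimes H_f)I_s-I_sH$ is $O(s^{1/2})$ relative to $\Hk+1$. By the joint spectral theorem, the square of $R\otimes1-(H\otimes1+1\otimes H_f+c_0)^{-1}$ is at most $1\otimes H_f$. Therefore
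\begin{equation}\label{Eq:Eta}
\eta(I_s\psi)\lesssim\|(H-\lambda)\psi\|+s^{1/2}\|(\Hk+1)\psi\|+\|\one_{|k|\le2s}|k|^{1/2}a(\cdot)\psi\|.
\end{equation}

\emph{Decay in the electron variables:} Let $\psi_n$ be critical at $\lambda$. We claim that
\begin{equation}\label{Eq:Decay}
\beta(L)\lesssim L^{-1/5}.
\end{equation}
Let $L$ be large, let $s_0$ be comparable to $L^{-10}$, and put $\Psi_n:=I_{s_0}\chi_{L^5}\psi_n$. All bounds in this step refer to $\limsup_n$ at fixed $L$. We use Lemma \ref{Lm:Cloud} with the trivial bound $\beta\le1$. Its estimates may be summed over $s$, because $|k|^{1/2}a(\cdot)\psi_n$ is $\h$-tight by Lemma \ref{Lm:Virial}.

First,
$$\|\one_{|k|\le2s_0}|k|^{1/2}a(\cdot)\chi_{L^5}\psi_n\|^2\lesssim\sum_{s\le4s_0}s(1+L^{10}s)\lesssim s_0 .$$
So \eqref{Eq:Eta} gives $\eta(\Psi_n)\lesssim L^{-5}$.

Second, let $f(x)$ be supported in $|x|\le L_1$, with $L_1\ge1$ and $|f|+|\nabla f|\lesssim1$. Up to $o(1)$, the vector $\varphi_{s_0}fa(\cdot)\psi_n$ equals a vector $v_n$ with $\|\la d\ra v_n\|\lesssim L_1+\log L$. We have $\one_{|\dG(d)|\ge T}\le\dG(\min\{1,|d|/T\})$. The electronic part of $D$ commutes with $\dG(d)$ and is $O(L_1)$ on $f\Psi_n$. Thus
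\begin{equation}\label{Eq:Dtail}
\|\one_{|D|\ge T}f\Psi_n\|^2\lesssim(L_1+\log L)^2/T\qquad(T\ge1).
\end{equation}

Now put $u_n:=(\chi_{2L}-\chi_{L/2})\Psi_n$ and decompose
$$1=\chi(|D|/L^{1/2})+\big[\chi(|D|/L^3)-\chi(|D|/L^{1/2})\big]+\big[1-\chi(|D|/L^3)\big]=:A_1+A_2+A_3 .$$
Since $\chi_{L_0}u_n=0$ and $\eta(u_n)\lesssim L^{-1}$, \eqref{Eq:Prop} gives $\|A_1u_n\|^2\lesssim L^{-1/2}$. By \eqref{Eq:Dtail}, $\|A_3u_n\|^2\lesssim L^{-1}$. For $A_2$ we take $h$ supported in $\frac12\le|\cdot|\le4$ and equal to $1$ on $1\le|\cdot|\le2$. We apply \eqref{Eq:Prop} to $\Psi_n$, and \eqref{Eq:Dtail} with $f=\chi_{L_0}$. Summing over $T=2^lL^{1/2}\le2L^3$, $l\ge0$, we find
$$\|A_2\Psi_n\|^2\lesssim\sum_T\big(T^{-1}\log^2L+TL^{-5}\big)\lesssim L^{-1/2}\log^2L .$$
The commutator of $A_2$ with $\chi_{2L}-\chi_{L/2}$ is $O(L^{-1/2})$. Altogether,
$$\|\one_{L\le|x|\le2L}\psi_n\|\le\|u_n\|\lesssim L^{-1/5}.$$
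Summation over dyadic annuli and tightness give \eqref{Eq:Decay}.

\emph{Construction of an eigenvector:} Inserting \eqref{Eq:Decay} in Lemma \ref{Lm:Cloud}, we obtain
\begin{equation}\label{Eq:IR}
\limsup_n\|q_s\chi_La(\cdot)\psi_n\|\lesssim Ls^{1/10}\qquad(s\le1\le L).
\end{equation}
This is summable in $s$. So if $s_n\to0$ slowly enough, then $\varphi_{s_n}\chi_La(\cdot)\psi_n$ is bounded and $\h$-tight for every $L$.

Consider the vectors $I_{s_n}\psi_n$. They are tight in $x$ and have bounded kinetic energy. On the support of $\chi_L$ they have a bounded expected number of photons in the first factor. By $1-\Gamma(Q)\le\dG(1-Q)$, these photons occupy finitely many modes up to an arbitrarily small error. With Rellich's theorem it follows that the reduced density matrices on $\cH_N$ are precompact in the trace norm. Let $\gamma$ be a limit point; it has trace one. By \eqref{Eq:Eta} and $\h$-tightness, $\eta(I_{s_n}\psi_n)\to0$. Hence $R\gamma=(\lambda+c_0)^{-1}\gamma$. This proves (i).

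\emph{Local finiteness:} Let $\psi$ be a normalized eigenvector with eigenvalue near $\lambda_0$. The constant sequence $\psi$ is critical by the virial theorem. So \eqref{Eq:IR} holds for $\psi$, with a constant independent of $\psi$.

A sequence as in (ii) is a Weyl sequence at $\lambda_0$ with $\la H'\ra_{\psi_n}=0$, and we may assume that it is critical. By the uniform bound just obtained and Lemma \ref{Lm:Virial}, $\chi_La(\cdot)\psi_n$ is bounded and $\h$-tight. The compactness argument above now applies to $\psi_n$ itself. This contradicts orthonormality and proves (ii).
\end{proof}

\section{Technical Lemmas}\label{sec:3}

By scaling, $\|\la y\ra^aq_sG\|+\|\la y\ra^{a+1}kq_sG\|\lesssim s^{1-a}$ for $s\le1$ and $0\le a\le2$. Summing over dyadic pieces, we get for $s\le1$
\begin{equation}\label{Eq:G}
\begin{gathered}
\|\one_{|k|\le2s}G\|\lesssim s,\qquad \||y|^2\varphi_sG\|+\||y|^3k\varphi_sG\|\lesssim s^{-1},\\
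\|\one_{|k|\le2s}|k|^{-1/2}G\|+\|\la y\ra^{1/2}(1-\varphi_s)G\|+\|\la y\ra^{3/2}k(1-\varphi_s)G\|\lesssim s^{1/2}.
\end{gathered}
\end{equation}
The same holds for $\tilde G,G',\tilde G'$. We put $m(k):=|k|^{-1/2}k$ and $\zeta(y):=y\chi(|y|)$. The matrix $\nabla\zeta$ is symmetric, and $\nabla\zeta\le1$. For $w\in C_0^\infty(\R^3)$ let $[w]:=\int|q||\hat w(q)|dq$. This seminorm is translation invariant, and $[w(\cdot/\ell)]=[w]/\ell$.

\begin{lemma}\label{Lm:Kernel}
Let $w(y)$ be a function and $\xi(y)$ a vector field, both in $C_0^\infty$. Let $\omega(k)$ have Lipschitz constant at most one. Then
\begin{gather*}
\|[\omega,w]\|+\|\sym(wk)-|k|^{1/2}w\,m\|\lesssim[w],\\
\|i[|k|,\sym(\xi\cdot k)]-m\cdot(\nabla\xi)m\|\lesssim[\nabla\xi].
\end{gather*}
\end{lemma}

\begin{proof}
Up to a constant, $w(y)$ has the kernel $\hat w(k-k')$. Since
$$|k|-|k'|=\frac{(k-k')\cdot(k+k')}{|k|+|k'|},$$
the kernel of the last commutator is the sum over $a,b$ of the kernels of $\partial_b\xi_a$, multiplied by $(k+k')_a(k+k')_b/(2|k|+2|k'|)$. This factor differs from $m_a(k)m_b(k')$ by $O(|k-k'|)$. That is trivial for $|k-k'|\ge|k|/2$, and otherwise it follows from the mean value theorem. In the same way, $\frac12(k+k')-|k|^{1/2}m(k')$ and $\omega(k)-\omega(k')$ are $O(|k-k'|)$. Young's inequality gives the claims.
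\end{proof}

Next we describe the localization of photons. Let $s\le1\le s\ell$. Let $j_0(y),\dots,j_M(y)$ be real with $\sum j_i^2=1$, each of them a constant plus a function $w\in C_0^\infty$ with $[w]\lesssim1/\ell$. Write $f=f_>+f_<$, where $f_>:=\one_{|k|\ge s}f$, and define the isometries
$$Jf:=(j_0f_>,\dots,j_Mf_>,f_<),\qquad \cJ:=\Gamma(J).$$
Then $\cJ\Phi(f)=\Phi(Jf)\cJ$. We call the first $M+1$ components the hard slots, and $\iota_i$ is the embedding of $\h$ in slot $i$. Let $\cN$ be the number of photons in the hard slots and $H_<$ the energy in the last slot. On $\cF$ the same symbols denote the number of photons with $|k|\ge s$ and the energy of the others. Let $\hat H_f$ be the field energy on the larger Fock space, where the dispersion in the hard slots is either $|k|$ or $\max\{|k|,s\}$.

\begin{lemma}\label{Lm:Loc}
\begin{itemize}
\item[a)] $\hat H_f\cJ-\cJ H_f$ preserves $\cN$ and has norm $\lesssim n/\ell$ on $\{\cN=n\}$.
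\item[b)] Let $x\in\R^3$, and let $j_i=1$ for $|y-\alpha x|\le\ell/2$. If $f=\iota_iG_x-JG_x$ or $f=\iota_i(G_x)_>-JG_x$, then
$$\|\Phi(f)\Psi\|\lesssim s\|(1+\cN+H_</s)^{1/2}\Psi\| .$$
The same holds for $\tilde G,G',\tilde G'$.
\end{itemize}
\end{lemma}

\begin{proof}
On one photon, the difference in a) consists of the commutators of the dispersion with the $j_i$, applied to $f_>$. So a) follows from Lemma \ref{Lm:Kernel}. In the hard slots of the vector $f$ in b), replacing $G$ and $G_>$ by $\varphi_sG$ costs $O(s)$. What remains has norm $\lesssim\|\one_{|y|\ge\ell/2}\varphi_sG\|\lesssim\ell^{-2}s^{-1}\le s$. The last slot is $-(G_x)_<$, which is covered by \eqref{Eq:G}.
\end{proof}

\begin{lemma}\label{Lm:Escape}
For small $\alpha$ and all $\lambda$, $\rho^\infty_{H_N}(\lambda)$ is at least
$$\min_{1\le M\le N}\ \inf_{\lambda_1\le\lambda-ME_*}\Big\{\rho_{H_{N-M}}(\lambda_1)+\tfrac12(\lambda-\lambda_1-ME_*)\Big\}.$$
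\end{lemma}

\begin{proof}
Let $\psi_n$ be escaping. By the pigeonhole principle there are $L=L_n\to\infty$ such that $\one_{|x|\le2NL}\psi_n\to0$ and $\one_{L\le|x_j|\le16L}\psi_n\to0$ for all $j$. For $A\subsetneq\{1,\dots,N\}$ put
$$f_A:=\prod_{j\in A}\chi(|x_j|/L)\prod_{j\notin A}\big(1-\chi(|x_j|/(8L))\big).$$
These functions have disjoint supports. We have $(H_N-\lambda)f_A\psi_n\to0$, and $\psi_n-\sum_Af_A\psi_n\to0$ in the graph norm. Since $H_N'$ is local in $x$, it suffices to treat one piece $f_A\psi_n$. It is antisymmetric in the variables of $A$. Let $M=N-|A|$.

Take $\ell=\alpha L$, $s$ comparable to $L^{-1/2}$, and two hard slots with dispersion $|k|$, such that $j_0=1$ for $|y|\le3\ell$ and $j_0=0$ for $|y|\ge7\ell$. Let $\hat H$ be the tensor sum of $H_{N-M}$ (electrons in $A$, slot $0$), $\Hfr_M$ (other electrons, slot $1$) and $H_f$ (last slot).

The omitted Coulomb terms are $O(1/L)$ on the support of $f_A$. By Lemma \ref{Lm:Loc} and $\cN+H_</s\le H_f/s$, the other terms of $\hat H\cJ-\cJ H_N$ are there $O(s^{1/2}+(s\ell)^{-1})=o(1)$ relative to $\Hk+1$. By \eqref{Eq:Comm} the same holds for $\hat H'\cJ-\cJ H_N'$. Thus, after normalization, $\cJ f_A\psi_n$ is a Weyl sequence for $\hat H$ with the same limiting expectation of the commutator. Lemma \ref{Lm:Mourre} b) and Theorem \ref{Thm:Free} give the claim.
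\end{proof}

The next lemma is a virial theorem for approximate eigenvectors. It identifies $\la H'\ra$ with the energy of the photons that disappear in the limit.

\begin{lemma}\label{Lm:Virial}
If $\psi_n$ is a tight Weyl sequence for $H=H_N$, then $\liminf\la H'\ra_{\psi_n}\ge0$. If it is critical, then $u_n:=|k|^{1/2}a(\cdot)\psi_n$ is $\h$-tight.
\end{lemma}

\begin{proof}
For $s\le1$ put $\ell:=s^{-5/4}$, $\xi(y):=\ell\zeta(y/\ell)$, and
$$b:=\varphi_s\sym(\xi\cdot k)\varphi_s,\qquad B:=\alpha^{-1}\sum_j\sym(\xi(\alpha x_j)\cdot p_j)+\dG(b).$$
Since $\|b|k|^{-1}\|\lesssim\ell$, we have $\|\dG(b)\psi\|\lesssim\ell\|H_f\psi\|$. So $B$ is $H$-bounded, and $\la i[H,B]\ra_{\psi_n}\to0$ for fixed $s$.

The form $i[H,B]$ is obtained from \eqref{Eq:Comm} by the following replacements. The explicit $p_j$ becomes $\sym((\nabla\xi)(\alpha x_j)p_j)$, the potential becomes $-\alpha^{-1}\sum\xi(\alpha x_j)\cdot\nabla_jV$, and $H_f$ becomes $\dG(i[|k|,b])$. The function $G'_x$ becomes
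$$i(\xi(\alpha x)\cdot k-b)G_x=i(1-\varphi_s^2)\,\xi(\alpha x)\cdot k\,G_x-i\varphi_s\sym\big((\xi(y)-\xi(\alpha x))\cdot k\big)\varphi_sG_x,$$
and similarly for $\tilde G'_x$.

As $\xi$ is uniformly Lipschitz, the new momentum and potential terms are uniformly bounded as forms. They equal the old ones for $\alpha|x|\le\ell$. In the norm $\|(1+|k|^{-1/2})\cdot\|$, the first term in the last display is $O(\ell s^{3/2})=O(s^{1/4})$. The second term is $-i\varphi_se^{-i\alpha k\cdot x}$ times
$$(\xi(y+\alpha x)-\xi(\alpha x))\cdot k\varphi_sG-\tfrac i2({\rm div}\,\xi)(y+\alpha x)\varphi_sG .$$
By \eqref{Eq:G} this function is bounded in the norm $\|\la y\ra^{1/2}\cdot\|$, uniformly in $x$ and $s$. By dominated convergence it tends to $dG$ in that norm as $s\to0$, locally uniformly in $x$. By Kato's inequality $\||k|^{-1/2}f\|\lesssim\||y|^{1/2}f\|$, this norm controls the field operators.

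By \eqref{Eq:IMS}, $\psi_n$ is tight also with respect to $\|\cdot\|_1$. It follows that
$$\lim_{s\to0}\limsup_n\big|\la H'\ra_{\psi_n}-\la\dG(|k|-i[|k|,b])\ra_{\psi_n}\big|=0.$$
Lemma \ref{Lm:Kernel} and $1-\nabla\xi\ge\one_{|y|\ge2\ell}$ give
\begin{equation}\label{Eq:Pos}
|k|-i[|k|,b]\ge\one_{|k|<s}|k|+\varphi_s\,m\cdot\one_{|y|\ge2\ell}\,m\,\varphi_s-C\ell^{-1}\one_{|k|\ge s}.
\end{equation}
The last term contributes $O((s\ell)^{-1})=O(s^{1/4})$. This proves the first claim.

For a critical sequence we conclude that $\one_{|k|<2s}u_n$ and $\one_{|y|\ge2\ell}(k/|k|)\varphi_su_n$ are asymptotically small when $s$ is small. By \eqref{Eq:Pull}, so is $\one_{|k|>K}u_n$ when $K$ is large. Since $\one_{|k|\le K}\one_{|y|<2\ell}$ is compact, $u_n$ is $\h$-tight.
\end{proof}

We now bound the photon cloud of a critical sequence. The operator $H-\lambda+|k|$ in \eqref{Eq:Pull} is in general not invertible. We use instead that photons move faster than the outermost electron.

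\begin{lemma}\label{Lm:Cloud}
Let $\alpha$ be small, $\lambda\le2$, and let $\psi_n$ be critical at $\lambda$. For every $s$ and every $L\ge1$ there are vectors $v_n$ with $q_s\chi_La(\cdot)\psi_n-v_n\to0$ and
$$\limsup_n\|\la d\ra v_n\|\lesssim\begin{cases}\beta(s^{-1/2})+Ls^{1/2},&s\le1,\\ L/s,&s\ge1.\end{cases}$$
\end{lemma}

\begin{proof}
Write $k=\omega\nu$ with $\nu\in S^2$. The map $f\mapsto\omega f(\omega\nu)$, extended by zero to $\omega<0$, embeds $\h$ isometrically in $L^2(\R\times S^2;\C^3)$. With $t:=i\partial_\omega$ we have $d=\sym(\omega t)$. Put $\bar s:=\min\{s,1\}$, $r:=\alpha\la x\ra$ and $\cL:=H-\lambda+\omega$. For either sign, let $\tau:=\bar s(\pm t-r)$ and $\tau_+:=\max\{\tau,0\}$. For $0<\epsilon\le1$ define
$$W(\tau):=(\tau+\la\tau\ra)\la\epsilon\tau\ra^{-2},\qquad F(\tau):=\int_{-\infty}^\tau W^2 .$$
Both functions are bounded. Uniformly in $\epsilon$, we have $|W'|\lesssim W/\la\tau\ra$ and $F+W^2\lesssim\la\tau_+\ra^4W$.

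\emph{An a priori estimate:} Let $U\in\dom(\cL)$ be supported in $s/2\le\omega\le2s$. We claim that
\begin{equation}\label{Eq:Apriori}
\bar s\|WU\|^2\lesssim|\la FU,\cL U\ra|+|\la W^2U,\cL U\ra|.
\end{equation}
We have $i[\cL,F]=\bar sW(\pm1-2\Re\nabla r\cdot\pi)W$ and $|\nabla r|\le\alpha$. Hence
$$\bar s\big(\|WU\|^2-2\alpha\|WU\|\|\pi WU\|\big)\le2|\la FU,\cL U\ra|.$$
Since $\pi^2\le2(H-\lambda)+C$, \eqref{Eq:IMS} gives
$$\|\pi WU\|^2\le2\Re\la W^2U,\cL U\ra-2\Re\la W^2U,\omega U\ra+C\|WU\|^2 .$$
Choose $\tilde q\in C_0^\infty((0,\infty);[0,1])$ equal to $1$ on $[\frac12,2]$, and put $\Theta:=\omega\tilde q(\omega/s)\ge0$. Then $\omega U=\Theta U$. In the variable $t$, the kernel of $\Theta$ is $s^2$ times a Schwartz function of $s(t-t')$. Also $|W(\tau)/W(\tau')-1|\lesssim|\tau-\tau'|\la\tau-\tau'\ra^C$. So $\|W\Theta W^{-1}-\Theta\|\lesssim\bar s$, and $\Re\la W^2U,\omega U\ra\ge-C\|WU\|^2$. For small $\alpha$, \eqref{Eq:Apriori} follows.

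Consequently, if such vectors $U_n$ are bounded and $\cL U_n=S_n+o(1)$, then
\begin{equation}\label{Eq:Source}
\limsup\|WU_n\|\lesssim\bar s^{-1}\limsup\|\la\tau_+\ra^4S_n\|,
\end{equation}
uniformly in $\epsilon$.

\emph{The source:} Take $U_n:=q_sa(\cdot)\psi_n$. By \eqref{Eq:Pull}, $S_n=-q_sS(\cdot)\psi_n$. For every $j$ we have $\tau_+\le\bar s|t-\alpha\nu\cdot x_j|$, and $e^{-i\alpha k\cdot x_j}$ translates $t$ by $\alpha\nu\cdot x_j$. Thus
\begin{equation}\label{Eq:Bump}
\|\la\tau_+\ra^4q_sG_{x_j}\phi\|\lesssim s\la s\ra^{-5}\|\phi\|
\end{equation}
for all $\phi$, \emph{without any weight in $x$}. The same holds for $\tilde G$. For $s\le1$, each additional factor $k$ or $|k|$ gains a factor $s$. For $s\ge1$ we obtain $\limsup\|WU_n\|\lesssim s^{-4}$.

For $s\le1$ we first remove the leading part of the source. Put $L_1:=2s^{-1/2}$, $X_j:=x_j\chi_{L_1}$ and $U_n':=igq_s\sum_jG_{x_j}\cdot X_j\psi_n$. Then
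$$\cL U'_n=gq_s\sum_jG_{x_j}\cdot\big\{i[H,X_j]+i(\omega-2\alpha k\cdot\pi_j+\alpha^2k^2)X_j\big\}\psi_n+o(1).$$
The operator $i[H,X_j]-2\pi_j$ is of first order, with bounded coefficients supported in $|x|\ge L_1$. By \eqref{Eq:IMS} it is $O(\beta(s^{-1/2}))+o(1)$ on $\psi_n$. The terms $2\pi_j$ cancel in $\cL(U_n+U_n')$. By \eqref{Eq:Bump}, the remaining source has weighted norm $\lesssim s(\beta(s^{-1/2})+sL_1)+o(1)$, and $\|WU'_n\|\lesssim sL_1$. Hence \eqref{Eq:Source} gives
$$\limsup\|WU_n\|\lesssim\beta(s^{-1/2})+s^{1/2}.$$

\emph{Conclusion:} On the support of $\chi_L$ we have $\la\bar st\ra\lesssim\sum_\pm(\tau+\la\tau\ra)+\bar sL$. Moreover $\limsup\|U_n\|\lesssim s^{-1/2}\la s\ra^{-4}$, by the bound on $H_f$ and, for large $s$, by \eqref{Eq:Pull}. Letting $\epsilon\to0$ at fixed $T$, we find that $\limsup\|\one_{|t|\le T}\la\bar st\ra\chi_LU_n\|$ is $\lesssim\beta(s^{-1/2})+Ls^{1/2}$ for $s\le1$ and $\lesssim Ls^{-4}$ for $s\ge1$. The constants do not depend on $T$.

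Put $v_n:=\tilde q(\omega/s)\one_{|t|\le T_n}\chi_LU_n$, where $T_n\to\infty$ slowly. By Lemma \ref{Lm:Virial}, $\chi_LU_n-v_n\to0$. Since $\|\la d\ra\tilde q(\omega/s)\la\bar st\ra^{-1}\|\lesssim\la s\ra$, the claim follows.
\end{proof}

\appendix

\section{Results Taken from Mourre Theory}

The following facts are standard. They apply to all Hamiltonians in this paper.

\begin{lemmaA}\label{Lm:Mourre}
Let $H$ be bounded below, let $e^{i\theta D}$ preserve $\dom(H)$, and let $e^{-i\theta D}He^{i\theta D}(H+i)^{-1}$ be smooth in norm.
\begin{itemize}
\item[a)] {\rm\cite[Section 7.2]{ABG}} The function $\rho_H$ is lower semicontinuous, and $\la H'\ra_\psi=0$ for every eigenvector $\psi$.
\item[b)] {\rm\cite[Theorem 8.3.6]{ABG}} If $H$ and $D$ are the tensor sums of two such pairs $(H_1,D_1)$ and $(H_2,D_2)$, then
$$\rho_H(\lambda)=\inf_{\lambda_1+\lambda_2=\lambda}\big(\rho_{H_1}(\lambda_1)+\rho_{H_2}(\lambda_2)\big).$$
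\item[c)] {\rm\cite{Mo,PSS,JMP}} On the open set $\{\rho_H>0\}$ the spectrum is purely absolutely continuous, and the limits in Theorem \ref{Thm:Main} c) exist locally uniformly. If $f\in C_0^\infty$ is supported there and $0<a'<a$, then
$$\|\la D\ra^{-a}e^{-itH}f(H)\la D\ra^{-a}\|=O(\la t\ra^{-a'}).$$
\item[d)] Let $R$ be bounded, with bounded first and second commutators with $D$. Let $h\in C_0^\infty(\R)$ and $F'=h^2$. Then $[R,h(D/T)]=O(T^{-1})$ and
$$[R,F(D/T)]=T^{-1}h(D/T)[R,D]h(D/T)+O(T^{-2}).$$
\end{itemize}
\end{lemmaA}

Part d) is the usual commutator expansion. It follows from the Fourier representations of $h$ and $F$ and Taylor's formula for $e^{-i\theta D}Re^{i\theta D}$.

\section{Free Electrons}

This appendix uses only \eqref{Eq:Comm}--\eqref{Eq:Pull}, \eqref{Eq:G}, and Lemmas \ref{Lm:Kernel} and \ref{Lm:Loc}. Constants depend on $M$ and $\kappa$.

\begin{theoremA}\label{Thm:Free}
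Let $M\ge1$ and let $\alpha$ be small. Then $\Hfr_M\ge ME_*+V/2$, and
$$\rho_{\Hfr_M}(\lambda)\ge\tfrac12(\lambda-ME_*)\qquad\text{for all }\lambda\ge ME_* .$$
\end{theoremA}

\subsection{One Electron}\label{sec:one}

For $s\le1$ let $\cF_s$ be the Fock space of the modes $|k|\ge s$. On $\C^2\otimes\cF_s$ we define
$$Y:=\alpha\,\dG(k)-g\Phi(G),\qquad h_s(P):=(P-Y)^2+g\sigma\cdot\Phi(\tilde G)+H_f,\qquad P\in\R^3 .$$
Let $e_s:=\inf\sigma(h_s(0))$ and $K(P):=h_s(P)-e_s$. Let $\Pi_0$ be the projection onto $\ker K(0)$. Inverses are taken on the orthogonal complement of the kernel.

\begin{lemmaA}\label{Lm:One}
For small $\alpha$ the following holds uniformly in $s$ and $P$.
\begin{itemize}
\item[a)] $|E_*|\lesssim g$, $|e_s-E_*|\lesssim gs$, $K(0)\ge\frac s2(1-\Pi_0)$, $\Pi_0Y\Pi_0=0$, and $\|K(0)^{-1/2}Y\Pi_0\|\lesssim g^{1/2}$.
\item[b)] $K(P)\ge0$, $s\cN\lesssim K(P)+gs$, $(P-Y)^2\le K(P)+Cg$, and
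$$P^2+K(0)\lesssim K(P)+K(P)^2,\qquad \pm P\cdot Y\lesssim\alpha^{1/4}\big(K(P)+K(P)^2\big).$$
\end{itemize}
\end{lemmaA}

\begin{proof}
We follow the iteration of \cite{Pi,FP}. At first let $|P|\le1$, and allow in $H_f$ any dispersion $\omega(|k|)$ with $\frac78|k|\le\omega\le|k|$. Let $e(P):=\inf\sigma(h_s(P))$ and $\Lambda:=h_s(P)-e(P)$, and let $\Pi$ project onto $\ker\Lambda$. In this proof $\|w\|_1:=\|(\Lambda+1)^{1/2}w\|$. Primes refer to $s'=s/2$, and the index ${\rm sh}$ to the shell $s'\le|k|<s$.

\emph{The gap:} Complex conjugation followed by $i\sigma_2$ is antiunitary, has square $-1$, and commutes with $h_s(P)$ and $Y$. So all eigenvalues have even multiplicity (Kramers' theorem, cf.\ \cite{LMS}). We claim that $\Pi$ has rank two, that $\Lambda\ge\frac s2(1-\Pi)$, and that $|e'(P)-e(P)|\lesssim gs$.

For $s=1$, regular perturbation theory gives the first two claims and $e(P)=P^2+O(g)$. For the induction step, note that $h_s(P-q)\ge e(P)-C|q|$ for all $q\in\R^3$. For small $q$ this follows from $(P-Y)^2\lesssim\Lambda+1$, and otherwise from $h_s\ge-Cg$. Therefore
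$$A:=h_s(P-\alpha\,\dG_{\rm sh}(k))-e(P)+H_{\rm sh}\ge(1-C\alpha)H_{\rm sh}.$$
On the vacuum of the shell, $A=\Lambda$. So $A$ has a two-dimensional kernel and a gap of at least $(\frac78-C\alpha)s'$. The difference $h_{s'}(P)-e(P)-A$ is the interaction with the shell. Since $\|G_{\rm sh}\|\lesssim s$, its form is bounded by
$$Cgs\|(A+1)^{1/2}\psi\|\,\|(\cN_{\rm sh}+1)^{1/2}\psi\|\lesssim g\la A+s\ra_\psi .$$
The min-max principle and Kramers' theorem give the claims for $s'$.

\emph{The effective mass:} By Kramers' symmetry, $\Pi Y\Pi=c\,\Pi$ with $c\in\R^3$. The reflection $f(k)\mapsto-f(-k)$ shows that $e$ is even. Thus $\nabla e(0)=0$, and $c=0$ for $P=0$. Put $\tilde Y:=Y-c$ and
$$\mu:=1+\|\Lambda^{-1}\tilde Y\Pi\|,\qquad \gamma:=\|\Lambda^{-1/2}\tilde Y\Pi\|.$$
For $s=1$ we have $\mu\lesssim1$ and $\gamma\lesssim g$. With $Z:=Y'-Y$,
$$\Lambda'=\Lambda+2\tilde Y\cdot Z+Z^2+g\sigma\cdot\Phi(\tilde G_{\rm sh})+\big[H_{\rm sh}-2(P-c)\cdot Z\big]+e(P)-e'(P).$$
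The bracket is a free field with a linear perturbation. Its ground state $f$ is a coherent vector of amplitude $O(g)$, with eigenvalue $O(g^2s)$, and $\|(\cN_{\rm sh}+1)^2Zf\|\lesssim gs$. Hence, for $w\in\dom(\Lambda)$,
\begin{equation}\label{Eq:Step}
\|(\Lambda'-\Lambda)(w\otimes f)\|\lesssim gs\|w\|_1,\qquad\|(\Lambda'-\Lambda)(w\otimes Zf)\|\lesssim gs^2\|w\|_1 .
\end{equation}

Let $\phi\in\ran\Pi$ be normalized and $w_a:=\Lambda^{-1}\tilde Y_a\phi$, so that $\|w_a\|_1\lesssim\mu$. Write $\phi\otimes f=\phi'+\phi^\perp$, where $\phi':=\Pi'(\phi\otimes f)$. By \eqref{Eq:Step} and the gap, $\|\phi^\perp\|\lesssim g$. In particular $\phi\mapsto\phi'$ maps $\ran\Pi$ onto $\ran\Pi'$. Also by \eqref{Eq:Step}, there is a number $\theta=O(gs)$ with
$$\Lambda'\Big(\phi\otimes f-2\sum_aw_a\otimes Z_af\Big)=\theta\,\phi\otimes f+O(gs^2\mu).$$
Applying $\Lambda'^{-1}(1-\Pi')$, we obtain $\|\phi^\perp\|_1\lesssim gs\mu+g\|\phi^\perp\|$, and so $\|\phi^\perp\|_1\lesssim gs\mu$. Consequently
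$$\tilde Y'_a\phi'=(1-\Pi')(\tilde Y_a+Z_a)\phi'=\Lambda'(w_a\otimes f)+O(gs\mu).$$
This gives $\mu'\le(1+Cg)\mu$, and hence $\mu\lesssim s^{-1/4}$. With \eqref{Eq:Step} it then gives
$$\gamma'\le(1+Cgs^{3/4})(\gamma+Cg^{1/2}s^{1/4}).$$
Thus $\gamma\lesssim g^{1/2}$ for all $s$. By second order perturbation theory, $\nabla^2e\ge2-8\gamma^2$. Hence
\begin{equation}\label{Eq:Convex}
K(P)\ge(1-Cg)P^2\qquad(|P|\le1).
\end{equation}

\emph{The photon number:} Let $P=0$ and $n:=\|\cN^{1/2}\Pi\|$. Then $f=\Omega$, and
$$\|\cN^{1/2}\phi^\perp\|\lesssim s^{-1/2}\|\phi^\perp\|_1\lesssim gs^{1/4}.$$
So $n'\le(1+Cgs^{3/4})(n+Cgs^{1/4})$, and $n\lesssim g$ for all $s$. For a given $s$ we use this with the dispersion $|k|-s/8$, and we take the resulting ground state as a trial vector for the original $h_s(0)$. This shows that
\begin{equation}\label{Eq:Number}
h_s(0)-\tfrac s8\cN\ge e_s-Cg^2s .
\end{equation}

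\emph{Conclusion:} From now on $\omega=|k|$. The bound on $(P-Y)^2$ is immediate. Put $\epsilon:=\alpha^{1/4}$, and note that $K(P)=K(0)+P^2-2P\cdot Y$.

For $|P|\le\epsilon$ we use \eqref{Eq:Convex} at $\pm P/\epsilon$ and get $\pm2P\cdot Y\le\epsilon K(0)+Cg\epsilon^{-1}P^2$. Hence $2K(P)\ge K(0)+P^2$, and b) follows with \eqref{Eq:Number}.

For $|P|\ge\epsilon$ we have $h^0:=(P-\alpha\,\dG(k))^2+H_f\ge\epsilon^2/4$. Hence $\|(K(P)-h^0)\psi\|\lesssim g\epsilon^{-2}\|h^0\psi\|$, and $g\epsilon^{-2}=\alpha$. So $K(P)$ and $h^0$ are comparable, and so are their squares. This gives $s\cN\le H_f\lesssim K(P)$ and
$$Y^2\lesssim\alpha^2H_f^2+g^2(H_f+1)\lesssim\alpha^2\big(K(P)+K(P)^2\big).$$
The rest of b) follows from $P^2\lesssim(P-Y)^2+Y^2$, from $K(0)\lesssim Y^2+H_f+g$, and from $\pm2P\cdot Y\le\alpha P^2+Y^2/\alpha$.

Since $K(P)\ge0$, the number $e_s$ is the bottom of the spectrum of $\Hfr_1$ with the coupling restricted to $|k|\ge s$. This restriction changes $\Hfr_1$ by $O(s^{1/2})$ relative to $\Hk+1$. So $e_s\to E_*$, and summing $|e_{s/2}-e_s|\lesssim gs$ completes the proof of a).
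\end{proof}

\subsection{Absence of Binding}

Let $H:=\Hfr_M$, so that $V\ge0$. For $0<\delta\le\alpha^{5/4}$ put $\ell:=\alpha/(5\delta)$, and choose $s$ with $\alpha^{-9/8}\delta\le s<2\alpha^{-9/8}\delta$. Then
$$s\lesssim\alpha^{1/8},\qquad(s\ell)^{-1}\lesssim\alpha^{1/8},\qquad gs\lesssim\alpha^{3/8}\delta .$$
On the set $\{V\le\delta\}$ the points $\alpha x_i$ have mutual distances at least $5\ell$. There we give each electron its own field. We use $\cJ$ with
$$j_i:=\sin\big(\tfrac\pi2\chi(2|y-\alpha x_i|/\ell)\big)\quad(1\le i\le M),\qquad j_0:=\Big(1-\sum_{i\ge1}j_i^2\Big)^{1/2},$$
and with the dispersion $\max\{|k|,s\}$ in the hard slots.

Let $\hat H$ be the Hamiltonian in which electron $i$ is coupled only to the modes $|k|\ge s$ of slot $i$. Let $P_i$ be the sum of $p_i$ and $\alpha$ times the momentum of these modes. After translating these modes by $\alpha x_i$, the kinetic momenta are $\hat\pi_i=P_i-Y_i$, and
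$$\hat H=Me_s+V+\cK,\qquad\cK:=\sum_iK_i(P_i)+H_{\rm u}+H_< .$$
Here $H_{\rm u}$ is the energy of the uncoupled modes in the hard slots; each of them has energy at least $s$. The terms of $\cK$ commute and are non-negative. By Lemma \ref{Lm:One},
$$s\cN+H_<\lesssim\cK+\delta,\qquad \hat\pi_i^2\lesssim\cK+1 .$$

Put $\nn\Xi^2:=\la\cK+\delta\ra_\Xi$. We claim that, as forms, for $\psi$ and $\Xi$ supported in $\{V\le\delta\}$,
\begin{equation}\label{Eq:Compare}
|\la\Xi,\hat H\cJ\psi\ra-\la\cJ^*\Xi,H\psi\ra|\lesssim\alpha^{1/8}\,\nn\Xi\;\nn{\cJ\psi}.
\end{equation}
For the field energy and the spin terms this is Lemma \ref{Lm:Loc}. For the kinetic terms, let $E_i:=\hat\pi_i\cJ-\cJ\pi_i$. This is the sum of $-i\nabla_i\cJ$ and a term $g\Phi(f)\cJ$ as in Lemma \ref{Lm:Loc} b). Since $\sum j_l^2=1$, we have $J^*\nabla_iJ=0$, and so
$$(\nabla_i\cJ)^*(\nabla_i\cJ)=\dG\big((\nabla_iJ)^*(\nabla_iJ)\big)\lesssim\delta^2\cN .$$
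Hence
$$\|E_i\psi\|\lesssim(\delta s^{-1/2}+gs\delta^{-1/2})\nn{\cJ\psi}\lesssim\alpha^{3/8}\delta^{1/2}\nn{\cJ\psi},$$
and likewise $\|E_i^*\Xi\|\lesssim\alpha^{3/8}\delta^{1/2}\nn\Xi$. The kinetic terms contribute $\la\hat\pi_i\Xi,E_i\psi\ra+\la E_i^*\Xi,\pi_i\psi\ra$ to the difference in \eqref{Eq:Compare}. As $\|\hat\pi_i\Xi\|\lesssim\delta^{-1/2}\nn\Xi$ and $\|\pi_i\psi\|\lesssim\delta^{-1/2}\nn{\cJ\psi}$, the claim follows.

Taking $\Xi=\cJ\psi$ we obtain
\begin{equation}\label{Eq:Lower}
\la H-ME_*-V\ra_\psi\ge\tfrac12\la\cK\ra_{\cJ\psi}-C\alpha^{1/8}\delta\|\psi\|^2 .
\end{equation}
So $H\ge ME_*+\frac34V$ on vectors supported in $\{\delta/4\le V\le\delta\}$. The same holds on vectors supported in $\{V\ge\alpha^{5/4}/4\}$, because $H\ge V-Cg$. For $M\ge2$ we take a dyadic IMS partition of unity in the variable $V$, subordinate to these sets. Since $|\nabla V|\lesssim V^2$, the localization error is $\lesssim\alpha^{5/4}V$. This proves
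\begin{equation}\label{Eq:NoBind}
H\ge ME_*+V/2 .
\end{equation}
For $M=1$ this is the definition of $E_*$.

\subsection{The Mourre Estimate}

\begin{proof}[Proof of Theorem \ref{Thm:Free}]
The first claim is \eqref{Eq:NoBind}. If $\lambda=ME_*$, we expand the inequality $e^{-i\theta D}He^{i\theta D}\ge\lambda$ in $\theta$ and find $\la H'\ra_{\psi_n}\to0$ for every Weyl sequence. If $\lambda-ME_*\ge\alpha^{5/4}/16$, the claim follows from \eqref{Eq:Crude}. So let
$$\lambda=ME_*+\delta/16,\qquad0<\delta\le\alpha^{5/4},$$
with $s$, $\ell$ and $\cJ$ as above. In this proof, $o(\delta)$ denotes a quantity whose ratio to $\delta$ tends to zero as $\alpha\to0$, uniformly in $\delta$.

\emph{Separation of the electrons:} Let $\psi_n$ be a Weyl sequence, and let $f$ be a smooth bounded function of $V/\delta$ that vanishes for $V\le\delta/4$ and equals $1$ for $V\ge\delta$. By \eqref{Eq:NoBind} and \eqref{Eq:IMS},
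$$\limsup\|f\psi_n\|^2\lesssim\delta\,\limsup\|\one_{\nabla f\ne0}\psi_n\|^2 .$$
We iterate this with nested cutoffs and use \eqref{Eq:IMS} once more for the norm $\|\cdot\|_1$. For large $n$, the normalized vector $\psi$ proportional to $\chi(2V/\delta)\psi_n$ then satisfies
$$\|\psi-\psi_n\|_1+\|(H-\lambda)\psi\|\lesssim\delta^{10}.$$
It is supported in $\{V\le\delta\}$. It suffices to prove $\la H'\ra_\psi\ge\delta/16-o(\delta)$. Put $\Psi:=\cJ\psi$. By \eqref{Eq:Lower}, $\nn\Psi^2\lesssim\delta$, and so $\la\cN\ra_\psi\lesssim\delta/s$.

\emph{Estimates on the hard photons:} For $|k|\ge s$, \eqref{Eq:NoBind} gives $H-\lambda+|k|\ge|k|/2$, and hence $H-\lambda+|k|\gtrsim s(\Hk+|k|+1)$. So \eqref{Eq:Pull} can be solved:
\begin{gather}
a(k)\psi=\sum_ie^{-i\alpha k\cdot x_i}u_i(k)+r(k),\label{Eq:Solve}\\
u_i(k):=-g\big(H-2\alpha k\cdot\pi_i+\alpha^2k^2-\lambda+|k|\big)^{-1}\big(2G(k)\cdot\pi_i+\tilde G(k)\cdot\sigma_i\big)\psi .\notag
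\end{gather}
The term $r$ comes from $(H-\lambda)\psi$. Since $\int|k|\|(H_f+|k|)^{-1/2}a(k)v\|^2dk\le\|v\|^2$, it satisfies
$$\int_{|k|\ge s}|k|\,\|(\Hk+|k|+1)^{1/2}r(k)\|^2dk\lesssim s^{-2}\delta^{20}.$$
This is negligible in all that follows. Differentiating the resolvent, we find
\begin{equation}\label{Eq:Symbol}
\|u_i(k)\|_1+|k|\|\nabla u_i(k)\|_1\lesssim g|k|^{-3/2}\la k\ra^{-5}.
\end{equation}
Taking the scalar product of \eqref{Eq:Pull} with $a(k)\psi$ and integrating over $|k|\ge s$, we get $\la\cN\Hk\ra_\psi\lesssim\la\cN\ra_\psi+g^2\lesssim\delta/s$. Since $s\cN\le H_f$,
\begin{equation}\label{Eq:N}
\|\cN^{1/2}\psi\|_1^2+\|\cN^{1/2}\pi_i\psi\|^2+s\|\cN\psi\|^2\lesssim\delta/s .
\end{equation}

Next we estimate $(\hat H\cJ-\cJ H)\psi$ in norm. By Lemma \ref{Lm:Loc}, the field energy contributes $\lesssim\ell^{-1}\|\cN\psi\|$, and the change of the coupling functions contributes $\lesssim gs^{1/2}\|(\Hk+1)\psi\|$. The derivatives of $\cJ$ contribute $\lesssim\delta(\|\cN^{1/2}\psi\|_1+\|\cN\psi\|)$. By \eqref{Eq:N}, all of these are $O(\delta^{1/2})$. Thus $\|\cK\Psi\|^2\lesssim\delta$, and Lemma \ref{Lm:One} b) gives
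\begin{equation}\label{Eq:Small}
\la P_i^2+K_i(0)\ra_\Psi\lesssim\delta,\qquad\la P_i\cdot Y_i\ra_\Psi=o(\delta).
\end{equation}

\emph{The distribution of the energy:} Put $T:=\sum_iP_i^2+V+H_<\ge0$, so that
$$\hat H-Me_s=T-2\sum_iP_i\cdot Y_i+\sum_iK_i(0)+H_{\rm u}.$$
Let $\Xi$ be the projection of $\Psi$ onto the kernel of $\sum K_i(0)+H_{\rm u}$. This projection commutes with $x$, $P_i$ and $H_<$. By Lemma \ref{Lm:One} a) and \eqref{Eq:Small}, we have $\|\Psi-\Xi\|^2\lesssim\delta/s\le\alpha^{9/8}$ and $\nn\Xi^2\lesssim\delta$, and
$$|\la\Xi,P_i\cdot Y_i\Psi\ra|\lesssim g^{1/2}\|P_i\Psi\|\,\|K_i(0)^{1/2}\Psi\|=o(\delta).$$
Inserting $\Xi$ in \eqref{Eq:Compare}, we obtain
\begin{equation}\label{Eq:T}
\la T\ra_\Psi\ge\la T\ra_\Xi=(\lambda-Me_s)\|\Xi\|^2+o(\delta)=\delta/16+o(\delta).
\end{equation}

\emph{The commutator:} We subtract from $D$ an operator that dilates the cloud of each electron about that electron. Put
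$$\xi_i(y):=\ell\zeta((y-\alpha x_i)/\ell),\qquad\xi:=\sum_i\xi_i,\qquad b:=\varphi_s\sym(\xi\cdot k)\varphi_s .$$
The $\xi_i$ have disjoint supports, so $\nabla\xi\le1$. Since $\|\dG(b)\psi\|\lesssim\ell$, we have $\la i[H,\dG(b)]\ra_\psi=O(\ell\delta^{10})=o(\delta)$. On the other hand,
\begin{multline*}
H'-i[H,\dG(b)]=\sum_i2\Re\pi_i\cdot\big(p_i-\dG(\nabla_ib)+g\Phi(G'_{x_i}+ibG_{x_i})\big)\\
+g\sum_i\sigma_i\cdot\Phi(\tilde G'_{x_i}+ib\tilde G_{x_i})+V+\dG(|k|-i[|k|,b]).
\end{multline*}

With $d_i:=\sym((y-\alpha x_i)\cdot k)$ we have
$$G'_{x_i}+ibG_{x_i}=-i(d_i-\varphi_sd_i\varphi_s)G_{x_i}-i\varphi_s\sym\big((y-\alpha x_i-\xi)\cdot k\big)\varphi_sG_{x_i}.$$
The first term is supported in $|k|\le2s$ and is $O(|k|^{-1/2})$. In the second, the vector field vanishes for $|y-\alpha x_i|\le\ell$. By \eqref{Eq:G} this term has norm $\lesssim\ell^{-2}s^{-1}\le s$. So these field terms, and likewise the spin terms, contribute
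$$\lesssim gs\|(1+\cN+H_</s)^{1/2}\psi\|\lesssim gs=o(\delta).$$
By Lemma \ref{Lm:Kernel}, $\dG(|k|-i[|k|,b])\ge H_<-C\cN/\ell$, and $\la\cN\ra_\psi/\ell=o(\delta)$. Hence
\begin{equation}\label{Eq:Almost}
\la H'\ra_\psi\ge\sum_i2\Re\la\pi_i\psi,(p_i-\dG(\nabla_ib))\psi\ra+\la V+H_<\ra_\psi-o(\delta).
\end{equation}

It remains to compare $p_i-\dG(\nabla_ib)$ with $\cJ^*P_i\cJ$. Write $\one_>:=\one_{|k|\ge s}$. Since $\cJ^*\nabla_i\cJ=0$, their difference is $\alpha\,\dG(z)$, where
$$z=\varphi_s\sym((\nabla\xi_i)k)\varphi_s-\one_>j_ik\one_>j_i\one_>=\varphi_s|k|^{1/2}w\,m\,\varphi_s+\one_>O(s)\one_>$$
and $w:=\nabla\xi_i-j_i^2$. Here we used $j_ikj_i=\sym(j_i^2k)$, Lemma \ref{Lm:Kernel}, and $\ell^{-1}\le s$. By \eqref{Eq:N}, the term $O(s)$ contributes $O(\alpha\delta)$ to \eqref{Eq:Almost}.

The bounded function $w$ vanishes within distance $\ell/2$ of every $\alpha x_l$. So \eqref{Eq:Solve} and \eqref{Eq:Symbol} give, up to the negligible term $r$,
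$$\|\one_{w\ne0}\,m\varphi_sa(\cdot)\psi\|\lesssim\ell^{-1}\sum_l\|\nabla_k(m\varphi_su_l)\|\lesssim g\ell^{-1}s^{-1/2}.$$
The same bound holds for $\one_{w\neq0}|k|^{1/2}\varphi_sa(\cdot)\pi_i\psi$, because $a(k)\pi_i=\pi_ia(k)+gG_{x_i}(k)$. So the term with $w$ contributes $O(\ell^{-2}s^{-1}\alpha g^2)=o(\delta)$.

Finally, $\cJ\pi_i\psi=(P_i-Y_i)\Psi-E_i\psi$ and $\|E_i\psi\|=o(\delta)$. With \eqref{Eq:Small} and \eqref{Eq:T}, inequality \eqref{Eq:Almost} becomes
$$\la H'\ra_\psi\ge\Big\la2\sum_iP_i^2+V+H_<\Big\ra_\Psi-o(\delta)\ge\la T\ra_\Psi-o(\delta)\ge\delta/16-o(\delta).$$
For small $\alpha$ this is at least $\delta/32=\frac12(\lambda-ME_*)$.
\end{proof}

\end{document}
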